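\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}
\newcommand{\spin}{\mathrm{spin}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Ad}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fsl}{\mathfrak{sl}}

\begin{document}
\title{Algebraic cycles on powers of the universal abelian threefold}
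\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tate's conjectures are proved, in every codimension, for toroidal
compactifications of all fibre powers of the universal principally polarized
abelian threefold. The rank of the group of algebraic classes equals the order
of the pole of the $L$-function. The $\ell$-adic conjecture holds over number
fields for a density one set of primes $\ell$, and over finite fields for a
density one set of characteristics. The hardest classes come from automorphic
forms of type $G_2$. In positive characteristic, each of these acquires a second
algebraic class, which does not lift.
\end{abstract}
\maketitle

The fibre powers $\X_g^n$ of the universal abelian variety over the moduli space
$\A_g$ are a natural testing ground for Tate's conjecture. Their dimension is
unbounded, and their cohomology contains the Galois representations of Siegel
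modular forms of all cohomological weights. Cycles on them were studied by Gordon
\cite{gordon} when $g=1$. When $g=2$, Weissauer \cite{weissauer} treated the
base, and Arapura \cite{arapura} the universal curve. Arapura's method is to show
that the automorphic part of the cohomology has no component of type $(p,p)$, so
that all cycles can be built from divisors. This fails in genus three. The group
$H^6(\A_3,V_{a,b,c})$ can contain cuspidal Tate classes when $a=b+c$. Gross and
Savin \cite{gross} predicted that such classes, which are attached to the group
$G_2$, come from Hilbert modular threefolds. Cauchi, Lemma and Rodrigues Jacinto
\cite{clr} constructed the candidate cycles with coefficients. They confirmed the
prediction for certain forms with a Steinberg component, assuming that an
archimedean integral does not vanish.

Let $X$ be a smooth toroidal compactification of $\X_3^n$, with $n$ arbitrary and
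without level structure. We prove that the rank of the group of algebraic classes
in $H^{2i}(X)$ is the order of the pole of its $L$-function at $s=i+1$, for every
$i$. We prove the $\ell$-adic Tate conjecture for $X$ over all number fields,
when $\ell$ lies in a set of density one. We also prove it for the reduction of
$X$ modulo $p$, when $p$ lies in a set of density one (theorem \ref{thm:main}).
Three constructions of cycles are needed. Loci of products account for the
residual classes, and this is detected by a modular symbol at the boundary.
Hilbert modular threefolds account for the classes of type $G_2$. Here we start
from a theorem of Gan and Savin \cite{gs}, and we replace the archimedean
integral by an algebraic argument in a Fock model. Finally, modulo $p$ each form
of type $G_2$ contributes a second Tate class, which we obtain from the first by
applying $p$-isogenies.

We rely on Ta\"ibi's computation of intersection cohomology \cite{taibi}, on
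Jin's nonvanishing theorem for central values \cite{jin}, and, in characteristic
zero only, on results of Dai \cite{dai} and Chenevier--Gan \cite{cg}. The
restriction on $\ell$ comes from \cite{dai}. We do not prove the Hodge conjecture
for $X$, and we do not treat higher level.

Moduli spaces are regarded as Deligne--Mumford stacks. Since cycles and
cohomology have coefficients in a field of characteristic zero, one may equally
well use coarse spaces. We fix an isomorphism $\Ql\cong\C$ and use this field for
coefficients. Cohomology is geometric, and in even total degree it is always Tate
twisted so that cycle classes have weight zero. An algebraic class is a linear
combination of cycle classes. An eigenform is a normalized cuspidal Hecke
eigenform for $SL_2(\Z)$.

\section{Cycles on Kuga varieties}

We begin by reducing the problem to local systems. Let the ground field be $\Q$
or $\F_p$, with $p\ne\ell$. Call a Galois representation \emph{negligible} if
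none of its irreducible subquotients has finite image. For a stack $S$ of finite
type, let $H_{2d}(S)$ be the dual of $H_c^{2d}(S)$. We say that $S$ satisfies (T)
if, for every $d$, the quotient of $H_{2d}(S)$ by the span of the cycles defined
over the algebraic closure is negligible. For smooth proper $S$, this implies
Tate's conjecture over every finite extension of the ground field. The use of
homology for arguing stratum by stratum goes back to Jannsen \cite{jannsen}; see
also \cite{payne}.

\begin{lemma}\label{lemma:strata}
\-
\begin{enumerate}
\item[(a)] If a closed substack $Z\subset S$ and its complement $U$ satisfy (T),
then so does $S$.
\item[(b)] If $S$ satisfies (T), then so do its open substacks, its quotients by
finite groups, and torsors over it under split tori.
\end{enumerate}
\end{lemma}

\begin{proof}
In the exact sequence $H_{2d}(Z)\to H_{2d}(S)\to H_{2d}(U)$, every algebraic
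class on $U$ lifts to one on $S$. This gives (a). The cokernel of the last map
has positive weights, so it is negligible. This gives (b) for open substacks. The
homology of a finite quotient is a direct summand, compatibly with cycles. A
torsor under a split torus is open in a vector bundle, which has the same
homology as its base up to a shift.
\end{proof}

Let $V_\lambda$ be the local system on $\A_g$ of highest weight $\lambda$. The
relative Chow motive of $\X_g^n$ over $\A_g$ is a finite sum of Tate twists of
motives which realize the $V_\lambda$ \cite{ancona}. So $H^*(\X_g^n)$ is a sum of
groups $H^i(\A_g,V_\lambda)$, and it makes sense to speak of algebraic classes in
these groups. They are preserved by Hecke operators. The groups vanish unless
$|\lambda|=\sum\lambda_j$ is even, which we assume from now on. They are
unchanged by reduction modulo $p\neq\ell$ \cite[chap VI]{fc}, and algebraic
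classes specialize to algebraic classes.

Let $IH^i(\A_g,V_\lambda)$ denote the intersection cohomology of the Satake
compactification $\A_g^*$. Its image in $H^i(\A_g,V_\lambda)$ is the part of
lowest weight, which we call the \emph{pure part}.

\begin{prop}\label{prop:reduce}
Let $X$ be a toroidal compactification of $\X_3^n$. There is a finite set of
pairs $(g,\lambda)$, with $g\le3$, having the following property. If for these
pairs and all even $i$ the pure part of $H^i(\A_g,V_\lambda)$ is negligible
modulo algebraic classes, then $X$ satisfies (T).
\end{prop}

\begin{proof}
The open stratum of $X$ is $\X_3^n$. Every other stratum is the quotient by a
finite group of a torsor, under a split torus, over some $\X_g^m$ with $g\le2$
\cite[chap IV \S5, chap VI \S1]{fc}. The quotient of $H^i(\A_g,V_\lambda)$ by its
pure part has positive weights. Now apply lemma \ref{lemma:strata}.
\end{proof}

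In characteristic $p$ there are more correspondences. Let $\hat T$ be a maximal
torus of $Spin_7(\C)$, the dual group of $PGSp_6$, and let $W$ be the Weyl group.
We write the weights of the spin representation as
$y_1^{\pm1}y_2^{\pm1}y_3^{\pm1}$, and those of the standard representation as
$1,y_j^{\pm2}$. Suppose that $t\in\hat T$ has eigenvalue $1$ in the spin
representation. After conjugating we have $y_1y_2y_3=1$ at $t$, and therefore
\begin{equation}\label{eq:spin}
\spin(t)\cong 1\oplus\std(t).
\end{equation}
Let $H_!^6$ denote the image of $H_c^6$ in $H^6$. It carries a nondegenerate
symmetric pairing, for which the Hecke operators are self-adjoint.

\begin{lemma}\label{lemma:isog}
Let $M\subseteq H^6_!(\A_3,V_\lambda)$ be a Hecke eigenspace and let $p\ne\ell$.
Suppose that its Satake parameter $c_p$ has eigenvalue $1$ with multiplicity two
in the spin representation. Let $M_1\subseteq M$ be the generalized eigenspace of
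Frobenius for the eigenvalue $1$. Then $M_1$ is a direct sum of two isotropic
subspaces, and the two projections preserve the classes which are algebraic over
$\overline\F_p$.
\end{lemma}

\begin{proof}
We use the description of Hecke correspondences modulo $p$ given in
\cite[chap VII \S4]{fc} and \cite{wedhorn}. The stack over $\F_p$ of isogenies
$\phi$ which multiply the principal polarization by $p^e$ is proper over $\A_3$
under both projections. Its ordinary locus is dense and six dimensional. A six
dimensional cycle on this stack, together with the map $\phi^*$ on coefficients,
acts on $H_c^*$ and $H^*$. It preserves algebraic classes, because $\phi^*$ is
induced by a morphism of abelian schemes. By density, the composition of two such
cycles can be computed on the ordinary locus. There the cycles form the Hecke
algebra of integral elements of the Siegel Levi subgroup, and the reduction of a
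Hecke operator at $p$ is given by the partial Satake transform.

Rescale by $p^{-e|\lambda|/2}$, so that multiplication by $p$ acts trivially. We
obtain an action of $R=\C[\hat T]^{S_3}$ on $M$. The subring $\C[\hat T]^W$ acts
by evaluation at $c_p$, and $y_1y_2y_3$ acts as Frobenius. Passing to the dual
isogeny gives an involution of $R$ which sends each operator to its adjoint. It
fixes $\C[\hat T]^W$ and inverts $y_1y_2y_3$. These generate the fraction field
of $R$, so the involution is induced by $t\mapsto t^{-1}$.

Choose $t\in\hat T$ conjugate to $c_p$ with $y_1y_2y_3=1$. By hypothesis, the
$R$-module $M_1$ is supported at the images of $t$ and $t^{-1}$ in $\hat T/S_3$.
These are distinct. Otherwise the three numbers $y_j^2$, whose product is $1$,
would be permuted by inversion. One of them would then be $1$, and
\eqref{eq:spin} would give multiplicity at least four. So $M_1$ is the sum of its
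localizations at the two points, and the projections are given by elements of
$R$. Each projection is adjoint to the other, so both summands are isotropic.
\end{proof}

\section{Consequences of Arthur's classification}

The space $IH^*(\A_g,V_\lambda)$ is a direct sum of Hecke eigenspaces
$IH^*_\psi$. They are indexed by Arthur parameters $\psi=\bigoplus\pi_j[d_j]$,
where the $\pi_j$ are self-dual cuspidal representations of general linear
groups, of level one. We write $[d]$ for $1[d]$. An eigenform $f$ is identified
with its automorphic representation, and $\rho_f$ is its Galois representation.
When $g=3$, we put
$$\lambda=(a,b,c),\qquad (A,B,C)=(a+3,b+2,c+1).$$
The following is the case $g\le3$ of Ta\"ibi's theorem \cite[thm 7.1.3]{taibi}.
The list of parameters and the parity conditions are worked out in
\cite[chap 9]{cr}, and genus two is also treated in \cite{petersen}.

\begin{thm}\label{thm:list}
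Let $g\le3$. The parameters for which $IH^*_\psi$ is nonzero in some even degree
are as follows.
\begin{enumerate}
\item[(I)] $\lambda=0$ and $\psi=[2g+1]$. The image of $IH_\psi^*$ in $H^*(\A_g)$
is generated by the Chern classes of the Hodge bundle.
\item[(II)] $g=2$ and $\lambda=(a,a)$ with $a$ even, or $g=3$ and
$\lambda=(a,a,0)$. Here $\psi=f[2]\oplus[2g-3]$, where $f$ is any eigenform of
weight $2a+2g$. The Betti numbers are $1,1$ in degrees $2,4$ if $g=2$, and
$1,2,1$ in degrees $4,6,8$ if $g=3$. All Galois composition factors are trivial.
\item[(III)] $g=3$, the space $M=IH^*_\psi$ lies in degree $6$, and $\psi$ is one
of
\begin{enumerate}
\item[(a)] $f[2]\oplus\Sym^2f'$, with $B$ even;
\item[(b)] $(f\otimes f'')\oplus\Sym^2f'$;
\item[(c)] a cuspidal representation of $GL_7$.
\end{enumerate}
\end{enumerate}
In case (III) there is a semisimple eight dimensional Galois representation
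$\rho_\psi$, unramified outside $\ell$ and crystalline at $\ell$. Its Hodge--Tate
weights are $\frac12(\pm A\pm B\pm C)$, and its Frobenius eigenvalues at $p$ are
those of $\spin(c_p)$. The semisimplification $M^{ss}$ is a summand of
$\rho_\psi$. It is a Tate twist of $\rho_f\otimes\rho_{f'}$ in (a) and (b), after
possibly exchanging $f$ and $f''$, and it is all of $\rho_\psi$ in (c).
\end{thm}

We will use the next result twice.

\begin{thm}[Jin \cite{jin}]\label{thm:jin}
If $f$ is an eigenform whose weight $k$ is divisible by $4$, then
$L(f,k/2)\neq0$.
\end{thm}

We first dispose of case (II). In genus two, the cycle used below was studied by
Petersen \cite{petersen2}.

\begin{prop}\label{prop:II}
In case (II), the image of $IH_\psi^*$ in $H^*(\A_g,V_\lambda)$ consists of
classes which are algebraic over $\overline\Q$.
\end{prop}

\begin{proof}
Set $k=2a+2g$, and let $\Lambda=\Z^{2g}$ have symplectic basis $e_j,e_j'$.
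Realize the dual of $V=V_\lambda$ as the span in $\Sym^a(\wedge^2\Lambda_\C)$ of
the vectors $(w\wedge w')^a$ with $w$ orthogonal to $w'$. The branches in Siegel
space of the finite map $\A_1\times\A_{g-1}\to\A_g$ correspond to orthogonal
splittings $\Lambda=\Lambda'\oplus\Lambda''$ with $\Lambda'$ of rank two. Let
$\omega'$ be the symplectic form of $\Lambda'$, extended by zero on $\Lambda''$.
Then $\omega'^a$ is a flat section of $V$ on $\A_1\times\A_{g-1}$. It is a
polynomial in divisor classes, so its Gysin image
$$\xi\in H^{2g-2}(\A_g,V)$$
is algebraic. We show that its $\psi$-component is nonzero by restricting to the
boundary.

Let $P=\Z e_1+\Z e_2$, and let $N$ be the unipotent radical of the stabilizer of
$P$. We identify $\mathfrak{sp}_{2g}$ with $\Sym^2\Lambda_\C$. Then the Lie
algebra $\fn$ is spanned by $\Sym^2P$ and, if $g=3$, by $Pe_3$ and $Pe_3'$. For
$v=se_1+te_2$, put $v'=te_1'-se_2'$ and
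$$\gamma_v=(v^2\wedge ve_3\wedge ve_3')\otimes(v\wedge v')^a
\in\wedge^{2g-3}\fn\otimes V^\vee,$$
where $ve_3$ and $ve_3'$ are omitted if $g=2$. The elements $v^2,ve_3,ve_3'$ span
a nilpotent subalgebra which kills $v$ and $v'$, so $\gamma_v$ is a Lie algebra
cycle. It depends $SL_2$-equivariantly on $v$, and it is homogeneous of degree
$k-2$. By the theorems of van Est and Kostant, the cohomology of
$\Gamma_P=SL_2(\Z)\ltimes N(\Z)$ is the direct sum of the groups
$H^i(SL_2(\Z),H^j(\fn,V))$. Restricting to $\Gamma_P$ and evaluating on
$\gamma_v$ therefore gives a map
$$r:H^{2g-2}(\A_g,V)\to H^1(SL_2(\Z),\C[s,t]_{k-2}).$$

To compute $r(\xi)$, consider the orbit of $SL_2(\R)N(\R)$ through
$\mathrm{diag}(iy,iy,\tau)$ in Siegel space, with $\tau$ general and omitted if
$g=2$. The orbit is $\HH\times N(\R)$. Remove the usual horoballs from $\HH$, so
that the quotient by $\Gamma_P$ is compact. As $y\to\infty$, this quotient tends
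to the boundary point $\tau\in\A_{g-2}$. The map
$\A_1^*\times\A_{g-1}^*\to\A_g^*$ is finite. So for large $y$ we meet only those
branches which pass through that point, that is, those for which
$P=(P\cap\Lambda')\oplus(P\cap\Lambda'')$. There are at most two
$\Gamma_P$-orbits of these, and the intersections are transverse.

One orbit, present only if $g=3$, is represented by
$\Lambda'=\langle e_3,e_3'\rangle$. This branch and its coefficient are invariant
under $SL_2(\R)$. Its dual class is represented by an $SL_2$-invariant cocycle in
$\wedge^4\fn^\vee\otimes V$, so it does not contribute to $r(\xi)$.

The other orbit is represented by $\Lambda'=\langle e_1,e_1'\rangle$. This branch
lies over the geodesic from $0$ to $i\infty$. Its fibres are orbits of a subgroup
of $N(\R)$, whose normal space has basis $e_1e_2,e_1e_3,e_1e_3'$. Since
$\omega'(v,v')=st$, the value on $\gamma_v$ of the class dual to a fibre is a
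nonzero constant times
$$2st\cdot s^{2g-4}\cdot(st)^a.$$
Thus $r(\xi)$ is Poincar\'e dual to a nonzero multiple of the modular symbol
$\{0,i\infty\}\otimes s^{a+2g-3}t^{a+1}$. Its pairing with $f$ is a nonzero
multiple of $L(f,k/2+g-2)$. This is nonzero, by theorem \ref{thm:jin} if $g=2$
and by the Euler product if $g=3$.

Hecke operators act on boundary cohomology through the Hecke algebra of the Levi
subgroup. On the $f$-part of the target of $r$, they act with standard parameter
$f|\cdot|^u\oplus f|\cdot|^{-u}\oplus[2g-3]$ for some $u$. Among the parameters
in (II), this can only be $\psi$. Hence the component $\xi_\psi$ satisfies
$r(\xi_\psi)\ne0$. It is algebraic, and we identify it with a generator of
$IH_\psi^{2g-2}$. Let $L$ be the class of the Hodge line bundle, which is ample
on $\A_g^*$. By hard Lefschetz, $L^{g-1}\xi_\psi$ spans the top degree of
$IH_\psi^*$.

It remains to treat the plane $IH^6_\psi$ when $g=3$. Let $I$ be the kernel of
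its map to $H^6(\A_3,V)$. We must show that $I$ and $L\xi_\psi$ span this plane.
By duality, $I^\perp$ consists of the classes which come from $H_c^6$.

Let $\mathcal I$ be the restriction of the intersection complex to the boundary
curve $\A_1^*$, normalized so that $V$ is in degree zero. Its stalks vanish above
degree $4$ at general points, and above degree $5$ everywhere. So it has
perverse degrees at most $5$. Let $\mathcal S$ be the quotient of
${}^p\cH^5(\mathcal I)$ of the largest weight allowed by purity. This is a
geometrically semisimple perverse sheaf, and $\xi_\psi$ gives a map
$$\Ql[1]\to\mathcal I[5]\to\mathcal S.$$
The germ of $\xi_\psi$ at a general point is nonzero, because $r(\xi_\psi)\ne0$.
It has the largest allowed weight, so the composite is nonzero, and therefore
split injective. As $L$ has positive degree on $\A_1^*$, the restriction of
$L\xi_\psi$ to $H^6(\A_1^*,\mathcal I)$ is nonzero. Hence $L\xi_\psi$ does not
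come from $H_c^6$, and $I\ne0$.

Suppose that $I$ were the line spanned by $L\xi_\psi$. This line is not
isotropic, by hard Lefschetz. The $\psi$-part of $H^6_!$, which is
$I^\perp/(I\cap I^\perp)$, would then be a nondegenerate line with trivial
Frobenius action. But the eigenvalues of $\spin(c_p)$ are $1,1,p^{\pm1}$ and four
numbers of absolute value $p^{\pm1/2}$. This contradicts lemma \ref{lemma:isog}.
\end{proof}

Now let $\psi$ be as in (III). Let $G$ be the Zariski closure of the image of
$\rho_\psi$, and let $T$ be a maximal torus of $G$. We say that $\psi$ is
\emph{of type $G_2$} if $T$ has a nonzero invariant in $M^{ss}$. Let $\pi^+$
denote the discrete series of $Sp_6(\R)$ with Harish-Chandra parameter
$(A,-C,-B)$. Automorphic $L$-functions will be centred at $s=1/2$, and we omit
finitely many Euler factors without comment.

\begin{lemma}\label{lemma:pole}
The group $G$ is connected, and $\dim\rho_\psi^T\le2$. If $\psi$ is of type
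$G_2$, then $A=B+C$. Moreover, there is a cuspidal representation $\pi$ of
$PGSp_6(\Ad)$, of level one and with parameter $\psi$, such that
$\pi_\infty|_{Sp_6(\R)}=\pi^+\oplus\overline{\pi^+}$ and $L(s,\pi,\spin)$ has a
simple pole at $s=1$.
\end{lemma}

\begin{proof}
A representation of $G/G^\circ$ gives a Galois representation with finite image
which is unramified outside $\ell$ and crystalline at $\ell$. It is unramified
everywhere, hence trivial. The Hodge--Tate cocharacter is conjugate into $T$, so
$\dim\rho_\psi^T$ is at most the number of zeros among $\pm A\pm B\pm C$. This
number is $2$ if $A=B+C$, and $0$ otherwise.

By Zucker's conjecture, proved by Looijenga and Saper--Stern, $M$ is the relative
Lie algebra cohomology of the discrete automorphic representations with parameter
$\psi$. Since it lies in degree $6$, all archimedean components which contribute
are discrete series \cite{vz}. These representations are therefore cuspidal
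\cite{wallach}. The discrete series with parameter $(\pm A,\pm B,\pm C)$
contributes in Hodge degree $\frac12(\pm A\pm B\pm C)$ \cite[chap VI \S5]{fc}. If
$\psi$ is of type $G_2$, then $0$ is a Hodge--Tate weight of $M$, and so it is a
Hodge degree by the comparison theorem \cite[chap VI \S6]{fc}. This produces
$\pi$.

Every element of the connected group $G$ has eigenvalue $1$ on $M^{ss}$. So
\eqref{eq:spin} gives
$$L(s,\pi,\spin)=\zeta(s)L(s,\pi,\std).$$
The last factor is holomorphic at $s=1$. It does not vanish there in cases (b)
and (c), by \cite{js}. In case (a), let $f$ have weight $k$. The only factor which
could vanish is the central value $L(f,k/2)$. The numbers $A,B,C$ are $k/2$,
$k/2-1$ and $k'-1$ in some order, where $k'$ is the weight of $f'$. All of them
exceed $1$, so $A-B=C>1$, and this forces $B=k/2$. As $B$ is even, theorem
\ref{thm:jin} applies.
\end{proof}

The proof showed that $M$ is cuspidal in case (III). By \cite{borel}, we can
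therefore identify it with the $\psi$-part of $H^6_!(\A_3,V_\lambda)$, and with
the $\psi$-part of the pure cohomology.

\section{Key nonvanishing}

In this section $\psi$ is of type $G_2$, and $\pi$ is the representation of
lemma \ref{lemma:pole}. In particular $a=b+c$. For an \'etale cubic $\Q$-algebra
$E$, the trace of the determinant pairing on $E^2$ gives an embedding of
$H_E=\mathrm{Res}_{E/\Q}SL_2$ into $Sp_6$.

\begin{thm}\label{thm:key}
The space $M$ contains a class $z$, algebraic over $\overline\Q$, with
$z\cdot z\neq0$.
\end{thm}

There are three steps. First we find a nonzero period over some $H_E$. Next we
show that $E$ is totally real and that the period is nonzero on the minimal
$K$-type. Finally we check that every relevant vector of that $K$-type is seen by
a cycle with coefficients. The first step follows known lines; compare
\cite[thm 3.1]{gan} and \cite{clr}. We give the argument because we do not assume
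that the theta lift is cuspidal.

\begin{lemma}\label{lemma:period}
There are an \'etale cubic algebra $E$ and a form $\varphi\in\pi$ such that
$$\int_{H_E(\Q)\backslash H_E(\Ad)}\varphi(h)\,dh\ne0.$$
\end{lemma}

\begin{proof}
Gan and Savin \cite[thm 10.1 and its proof]{gs} show that a pole of
$L(s,\pi,\spin)$ at $s=1$ forces $\pi$ to have a nonzero theta lift to the
automorphism group of some octonion algebra. The kernel is the minimal
representation of a group of type $E_7$. If the algebra were definite, then
$\pi_\infty$ would be a sum of highest and lowest weight modules \cite{gross},
which it is not. So we get a nonzero space $\Sigma$ of functions $\Phi$ on the
split group $G_2$. They are not all constant, because the correspondence respects
Satake parameters and $\psi\ne[7]$.

Let $\alpha$ and $\beta$ be the short and long simple roots. Let $N$ be the
Heisenberg subgroup, with centre $Z=U_{2\beta+3\alpha}$. Its automorphic
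characters are indexed by binary cubics $q=\sum q_jx^{3-j}y^j$, where $q_j$
corresponds to the root $\beta+j\alpha$. Write $\Phi_q$ for the Fourier
coefficient. Let $J$ be the cubic Jordan algebra of endomorphisms of $\Q^6$ which
are self-adjoint for the symplectic form, and let $\mathrm{Nm}$ be its norm. We
recall the Fourier expansion of a form $\theta$ in the minimal representation
(see \cite{grs} and \cite{clr}). If $q_0=1$, then
$$\theta_q=\sum_{Y\in J,\ \mathrm{Nm}(x+yY)=q}\theta_Y.$$
Here $\theta_Y$ is the coefficient along the Heisenberg subgroup of $E_7$ at the
rank one element $(1,Y,Y^\#,\mathrm{Nm}\,Y)$. It is left invariant under the
adelic points of any unipotent subgroup of the Levi factor which fixes that
element.

Suppose that all the periods in the lemma vanish. If $q$ is separable, we may
assume that $q_0=1$. The elements $Y$ in the sum then form one orbit under
$Sp_6(\Q)$, with stabilizer $H_E$, where $E=\Q[Y]$. Unfolding shows that
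$\Phi_q=0$.

Let $U$ be the unipotent radical of the other maximal parabolic subgroup, with
centre $Z'=U_{\beta+3\alpha}Z$. Then $U/Z'$ is a three dimensional Heisenberg
group. If $\Phi_{xy^2}\neq0$, some Fourier--Jacobi coefficient along $U$ is a
nonzero genuine function on the metaplectic cover of $SL_2(\Ad)$. Such a function
cannot equal its constant term, because it would then be constant. But its other
Fourier coefficients are integrals of coefficients attached to the separable
cubics $x(y^2+mx^2)$, $m\ne0$. Therefore $\Phi_q=0$ unless $q$ is a multiple of a
cube.

It follows that the constant term $\Phi_{Z'}$ is $\sum_{m\in\Q}\Phi_{mx^3}$, so
it is invariant under $U_{\beta+\alpha}(\Ad)$. It is also invariant under the
reflection $s_\beta$, hence under $U_\alpha(\Ad)$, and hence under $U(\Ad)$. So
$\Phi_{x^3}$ equals its own average over $U_\alpha(\Q)\backslash U_\alpha(\Ad)$.
We unfold this average on $U_\alpha\times PGSp_6$. The sum is now over nilpotent
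$Y$, on which $U_\alpha$ acts by $Y\mapsto Y(1+tY)^{-1}=Y-tY^2$. Take the
isotropic plane $\im Y^2$ if $Y^2\ne0$, the plane $\im Y$ if $Y^2=0\neq Y$, and
any isotropic plane if $Y=0$. The unipotent radical of its stabilizer in $Sp_6$
moves $Y$ only by multiples of $Y^2$. So this radical lifts to a unipotent
subgroup of the stabilizer of $Y$ in $U_\alpha\times Sp_6$. Since $\pi$ is
cuspidal, $\Phi_{x^3}=0$.

Thus $\Phi_Z=\Phi_{Z'}=\Phi_N$. This function is invariant under $N(\Ad)$ and
both simple reflections, so it is constant. Subtract the constant from $\Phi$.
Every automorphic character of $Z'$ is rationally conjugate to one which is
trivial on $Z$, so the difference vanishes. Hence $\Sigma$ consists of constants,
a contradiction.
\end{proof}

We turn to the real place, where we work with Harish-Chandra modules. Let
$K=U(3)$, and write $\tau_\nu$ for its representation of highest weight $\nu$.
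The minimal $K$-type of $\pi^+$ is
$$\tau=\tau_{(A+1,-C-1,-B)}=\tau_{(a+4,-c-2,-b-2)}.$$
The highest weights of the other $K$-types are obtained by adding the noncompact
roots $\epsilon_1+\epsilon_j$, for any $j$, and $-\epsilon_i-\epsilon_j$, for
$i,j\geq2$ \cite{vz}. In particular, their first coordinate is at least $A+1$. We
embed $SL_2(\R)^3$ and $SL_2(\R)\times SL_2(\C)$ so that they meet $K$ in the
diagonal torus $T_K$ and in $U(1)\times SU(2)$ respectively.

\begin{lemma}\label{lemma:real}
Let $\mathcal P$ be a nonzero linear form on $\pi^+$.
\begin{enumerate}
\item[(a)] $\mathcal P$ is not invariant under $\fsl_2(\R)\oplus\fsl_2(\C)$.
\item[(b)] If $\mathcal P$ is invariant under $\fsl_2(\R)^3$, then it is nonzero
on $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
We transfer the question to $O(2,4)$. Let $K'=SO(2)\times SO(4)$, and write the
complexified Lie algebra as $\fo=\mathfrak k'\oplus\fq^+\oplus\fq^-$. Denote
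$K'$-types by $(m;j_1,j_2)$, with $j_1\geq|j_2|$. Let $\cF_r$ be the Fock model
for $Sp_{2r}(\R)\times O(2,4)$ \cite{kv}. It is the polynomial ring in vectors
$z_+,z_-\in\C^r$, of $SO(2)$-weights $\pm1$, and four covectors $w_1,\dots,w_4$.
The natural action of $U(r)$ is twisted by $\det^{-1}$, and $\fq^\pm$ acts by
operators of the form $z_\pm w+\partial_{z_\mp}\partial_w$. By the theta
correspondence for discrete series \cite[thm 15]{paul}, there is a surjection
$$\cF_3\to\pi^+\otimes\sigma,$$
where $\sigma$ is the discrete series of $SO_0(2,4)$ with parameter $(A;B,C)$. As
$A>B$, it is a lowest weight module. Its lowest $K'$-type is $\mu=(A+2;B-1,C)$.
Applying $\mathcal P$ gives a surjection $\Psi:\cF_3\to\sigma$.

Let $\Pi$ be the space of $\fsl_2$-coinvariants of $\cF_1$. Let $\cH_d$ denote
the harmonic polynomials of degree $d$ in $w$. Then
$$\cF_1=\bigoplus_{m\in\Z,\ d\geq0}(m)\otimes\cH_d\otimes
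D^+_{|m|+1}\otimes D^-_{d+2},$$
where $D_j^\pm$ is the $\fsl_2$-module of lowest weight $j$, respectively highest
weight $-j$. The coinvariants of $D_i^+\otimes D_j^-$ vanish unless $i=j$, and
then they are spanned by the product of the extreme vectors. So
$$\Pi=\Pi^+\oplus\Pi^-,\qquad\Pi^\pm=\bigoplus_{d\ge0}z_\pm^{d+1}\cH_d.$$
Both summands are $\fo$-stable, because the weight $m=0$ is missing. The vector
$z_+$ is killed by $\fq^-$. It generates $\Pi^+$ under $\fq^+$, as one sees by
applying powers of the operator attached to an isotropic $w$.

We make the following claim.
\begin{quote}
$(*)$ If $\mathcal N$ is an $(\fo,K')$-module and there is a nonzero map
$\Pi\otimes\mathcal N\to\sigma$, then $\mathcal N$ contains a $K'$-type with
$m>j_1$.
\end{quote}
Suppose that the map is nonzero on $\Pi^-\otimes\mathcal N$. Then $\mathcal N$
shares a $K'$-type with $\Pi^+\otimes\sigma$. All types of $\Pi^+$ and of
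$\sigma$ satisfy $m>j_1$, and this inequality is preserved by tensor products.
Suppose instead that the map is nonzero on $\Pi^+\otimes\mathcal N$, and view it
as an invariant form on $\Pi^+\otimes\sigma^\vee\otimes\mathcal N$. The tensor
product of the lowest weight module $\Pi^+$ and the highest weight module
$\sigma^\vee$ is generated by $z_+\otimes\mu^\vee$. This follows by induction on
the total distance from the extreme types. So the form is nonzero on
$z_+\otimes\mu^\vee\otimes\mathcal N$, and $\mathcal N$ contains $(A+1;B-1,C)$.
This proves $(*)$.

If $\mathcal P$ were invariant as in (a), then $\Psi$ would factor through
$\Pi\otimes\mathcal N$, where $\mathcal N$ is the space of
$\fsl_2(\C)$-coinvariants of $\cF_2$. The multiplicity space of $(m;j_1,j_2)$ in
$\cF_2$ is a tensor product $D\otimes D'$ of $\mathfrak{sp}_4$-modules. Here $D$
consists of the polynomials in $z_\pm$ of weight $m$, so its $SU(2)$-types are
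$\Sym^d$ with $d\geq|m|$. The module $D'$ is an irreducible highest weight
module, whose top $U(2)$-type restricts to $\Sym^{j_1-|j_2|}$ \cite{kv}. The
complexified noncompact part of $\fsl_2(\C)$ projects onto the space of lowering
operators in $\mathfrak{sp}_4$. So the top type generates $D'$ under
$\fsl_2(\C)$. The coinvariants of $D\otimes D'$ are therefore a quotient of the
$SU(2)$-coinvariants of $D\otimes\Sym^{j_1-|j_2|}$. These vanish when $m>j_1$,
which contradicts $(*)$.

In (b), the map $\Psi$ factors through $\Pi^{\otimes3}$. No type of
$\Pi^+\otimes\Pi^-$ has $m>j_1$, because the constituents of
$\cH_d\otimes\cH_{d'}$ satisfy $j_1\geq d-d'$. The same is clear for
$\Pi^-\otimes\Pi^-$. Applying $(*)$ to each of the three factors, we see that
$\Psi$ factors through $(\Pi^+)^{\otimes3}$. The vectors of weight $A+2$ in this
module are represented by polynomials of degree $A+2$ in $z_+$, degree $0$ in
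$z_-$, and degree $A-1$ in $w$. So $\Psi$ is nonzero on the $\mu$-isotypic part
of this space of polynomials.

Now $A-1=(B-1)+C$. In this degree, the only Schur functor of $\C^4$ which
contains the $SO(4)$-type $(B-1,C)$ is the one of shape $(B-1,C)$. By Cauchy's
formula, $K$ acts on the multiplicity space of $\mu$ as
$$\tau_{(A+2,0,0)}\otimes\tau_{(0,-C,1-B)}\otimes{\det}^{-1}.$$
By Pieri's rule, this is the sum of $\tau$ and of types whose first coordinate is
less than $A+1$. The latter do not occur in $\pi^+$. So these polynomials map
into $\tau\otimes\sigma$, and $\mathcal P|_\tau\neq0$.
\end{proof}

Let $\fp$ be the complexified noncompact part of $\mathfrak{sp}_6(\R)$. The
cohomology of $\pi^+$ with coefficients in $V_\lambda\cong V_\lambda^\vee$ is
spanned by a $K$-map
$$\omega:\wedge^6\fp\otimes V_\lambda\to\tau\subset\pi^+.$$
The type $\tau$ occurs once in the source, as the Cartan product of
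$\tau_{(4,-2,-2)}\subset\wedge^6\fp$ and the extremal type
$\tau_{(a,-c,-b)}\subset V_\lambda$ \cite{vz}. Let $H=SL_2(\R)^3$, and let
$\delta\in\wedge^6\fp$ generate the top exterior power of the noncompact part of
its Lie algebra. The next lemma is related to the computations in
\cite[\S4]{clr}.

\begin{lemma}\label{lemma:vector}
The map $V_\lambda^H\to\tau^{T_K}$ given by $v\mapsto\omega(\delta\otimes v)$ is
surjective.
\end{lemma}

\begin{proof}
When $\nu_1+\nu_2+\nu_3=0$, realize $\tau_\nu$ as the part of bidegree
$(\nu_1-\nu_2,\nu_2-\nu_3)$ of the ring
$$\C[u_1,u_2,u_3,u_1^*,u_2^*,u_3^*]\big/\big(\textstyle\sum u_ju_j^*\big),$$
twisted by $\det^{\nu_2}$. Cartan products become products in this ring. The
$T_K$-invariants are generated by $u=u_1u_2u_3\in\tau_{(2,-1,-1)}$ and the
elements $u_ju_j^*\in\tau_{(1,0,-1)}$. In particular, $\tau^{T_K}$ consists of
$u^{c+2}$ times the forms of degree $b-c$ in the $u_ju_j^*$.

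The projection of $\delta$ to $\tau_{(4,-2,-2)}$ is a multiple of $u^2$. To see
that it is nonzero, write $\fp=\Sym^2\C^3\oplus\Sym^2(\C^3)^\vee$. For any nonzero
$x\in\C^3$, this $K$-type contains the line
$\wedge^3(x\cdot\C^3)\otimes\wedge^3\Sym^2(x^\perp)$. For $x=(1,1,1)$, both
$x\cdot\C^3$ and $\Sym^2(x^\perp)$ project isomorphically onto the diagonal
tensors. So this line is not orthogonal to $\delta$.

It remains to prove that $V_\lambda^H$ projects onto
$\tau_{(a,-c,-b)}^{T_K}$. Under the Borel--Weil theorem, the projection is
restriction of sections to a closed $K_\C$-orbit in the flag variety. It is
therefore compatible with Cartan products. Since
$\lambda=(b-c)(1,1,0)+c(2,1,1)$, it suffices to treat these two weights. The type
$\tau_{(1,0,-1)}\subset V_{1,1,0}$ is a copy of $\fsl_3$. Its diagonal matrices
are the differences of the symplectic forms of the three planes preserved by $H$
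and their linear combinations, so they are $H$-invariant. Let $h_1,h_2$ be a
basis for them. Then
$$h_1\wedge h_2\in\wedge^2V_{1,1,0}=V_{2,1,1}\oplus V_{2,0,0}$$
is $H$-invariant. The weight $(2,-1,-1)$ occurs only in $V_{2,1,1}$. The
projection of $h_1\wedge h_2$ to $\tau_{(2,-1,-1)}$ is the cubic form
$x\mapsto\det(x,h_1x,h_2x)$, which is a nonzero multiple of $u$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:key}]
Choose $E$ as in lemma \ref{lemma:period}. The finite part of $\pi$ is spanned by
translates of its spherical vector $\varphi^0$. So the period is nonzero on
$\pi_\infty\otimes g\varphi^0$ for some $g\in PGSp_6(\Ad_f)$. After applying
complex conjugation, we may assume that it is nonzero on
$\pi^+\otimes g\varphi^0$. We choose $K$ adapted to $H_E(\R)$ as above. By
continuity, the period is nonzero on $K$-finite vectors. Lemma
\ref{lemma:real} shows that $E$ is totally real and that the period is nonzero on
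$\tau$, hence on $\tau^{T_K}$. By lemma \ref{lemma:vector}, it is nonzero on
$\omega(\delta\otimes v)\otimes g\varphi^0$ for some $v\in V_\lambda^H$.

The element $g$ determines a Hilbert modular threefold
$Y=\Gamma\backslash\HH^3$ with a finite map to $\A_3$, and $v$ determines a flat
section of $V_\lambda$ on $Y$. The tensor invariants of $SL_2^3$ are generated in
degree two, where they are divisor classes. So the Gysin image of $v$ is an
algebraic class $[Y,v]\in H^6(\A_3,V_\lambda)$.

The closed form attached to $\omega$ and $\varphi^0$ is rapidly decreasing, so it
defines a Hecke eigenclass in $H^6_c$ with parameter $\psi$ \cite{borel}. Its
pairing with $[Y,v]$ is an integral over $Y$. By strong approximation for $H_E$,
this is a nonzero multiple of the period just considered. Hence $[Y,v]$ has a
nonzero component in $M$, and this component is algebraic.

The Hecke eigenvalues are real, so $M$ and its space of algebraic classes are
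defined over $\R$. Choose a nonzero real algebraic class $z\in M$. It is
primitive because $IH^8_\psi=0$. The Hodge--Riemann relations for intersection
cohomology give $z\cdot z\ne0$.
\end{proof}

\section{The Tate conjectures}

We can now prove the main theorem. By the rank of a space of algebraic classes we
mean its dimension in cohomology. For $L$-functions we use the usual
normalization, without a Tate twist.

\begin{thm}\label{thm:main}
Let $n\geq0$, and let $X$ be a smooth proper toroidal compactification of
$\X_3^n$.
\begin{enumerate}
\item[(A)] For a set of primes $\ell$ of density one, the $\ell$-adic Tate
conjecture holds for $X$ in every codimension and over every number field.
\item[(B)] For every $i$, the order of the pole of $L(H^{2i}(X),s)$ at $s=i+1$ is
the rank of the space of algebraic classes of codimension $i$ on
$X_{\overline\Q}$.
\item[(C)] Let $\ell$ be any prime. For a set of primes $p$ of density one, the
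$\ell$-adic Tate conjecture holds for $X$ in every codimension and over every
finite field of characteristic $p$. More precisely, the generalized eigenspaces
of Frobenius on $H^{2i}(X_{\overline\F_p},\Ql(i))$ for roots of unity are spanned
by algebraic cycles.
\end{enumerate}
\end{thm}

\begin{proof}
For (A) and (C) we verify the hypothesis of proposition \ref{prop:reduce}. Only
finitely many parameters $\psi$ are involved, so it is enough to find a set of
density one for each. Those of types (I) and (II) contribute only algebraic
classes, by theorem \ref{thm:list} and proposition \ref{prop:II}. These classes
remain algebraic modulo $p$. So let $\psi$ be as in (III), with $M$, $G$ and $T$
as before.

We start with (A). Since $G$ is connected, a constituent of $M^{ss}$ with finite
image is trivial. If there is none, then $M$ is negligible. If there is one, then
$\psi$ is of type $G_2$, and theorem \ref{thm:key} gives a nonzero algebraic
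class. It then suffices to show that the trivial representation occurs only once.
In cases (a) and (b), this follows from the irreducibility of $\rho_f$ and
$\rho_{f'}$ \cite{ribet}. In case (c), equation \eqref{eq:spin} and Chebotarev's
theorem give $M^{ss}=1\oplus\rho_7$. Here $\rho_7$ is the Galois representation
of the regular algebraic self-dual cuspidal representation $\psi$ of $GL_7$. By
Dai's theorem \cite[thm 1.2]{dai}, $\rho_7$ is irreducible at all places above a
set of primes $\ell$ of density one. This proves (T) over $\Q$ for these $\ell$.

Next we prove (C), discarding the finitely many primes at which the
compactification has bad reduction. The eigenvalues of Frobenius elements on
$\rho_\psi$ have bounded degree over $\Q_\ell$. So there is an integer $m$ such
that those which are roots of unity are $m$th roots of unity. Consider the
elements $h\in G$ such that $h^m$ has eigenvalue $1$ on $\rho_\psi$ with
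multiplicity greater than $\dim\rho_\psi^T$. They form a proper closed subset of
the connected group $G$, stable under conjugation. By \cite{serre}, Frobenius
avoids this subset for a set of primes $p$ of density one. For such $p$, the only
eigenvalue on $M$ which is a root of unity is $1$, and the generalized eigenspace
$M_1$ has dimension $\dim(M^{ss})^T\le2$.

If $\psi$ is not of type $G_2$, then $M_1=0$. Otherwise $\spin(c_p)$ has
eigenvalue $1$ with multiplicity exactly two, and lemma \ref{lemma:isog} applies.
The class $z$ of theorem \ref{thm:key} specializes to an algebraic class in
$M_1$. Since $z\cdot z\neq0$, its components in the two isotropic summands are
both nonzero. They are algebraic and linearly independent, so they span $M_1$.
This proves (T) over $\F_p$, which is (C).

Finally we prove (B). The rank does not depend on $\ell$, so we may take $\ell$
as in (A). The pure even cohomology of the boundary strata has only trivial
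composition factors, by theorem \ref{thm:list}. Hence the semisimplification of
$H^{2i}(X)$ is a sum of trivial representations and of representations $M^{ss}$
from case (III). By (T), the rank is the multiplicity of the trivial
representation. So we must show that the order of the pole of $L(M,s)$ at $s=1$
is the multiplicity of the trivial representation in $M^{ss}$.

For $\rho_f\otimes\rho_{f'}$ this is classical Rankin--Selberg theory. In case
(c), we have $L(M,s)=L(s,\pi,\spin)$ for a holomorphic Siegel eigenform $\pi$ of
level one \cite{cr}. If the trivial representation occurs, then it occurs once,
and the pole is simple by lemma \ref{lemma:pole}. Conversely, if there is a pole,
then almost all $c_p$ lie in $G_2(\C)$ by \cite[thm 1.1]{gs}. The trivial
representation then occurs, by \eqref{eq:spin} and Chebotarev's theorem. It
remains to exclude a zero at $s=1$. Chenevier and Gan \cite{cg} prove that
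$L(s,\pi,\spin)$ is the $L$-function of an isobaric automorphic representation of
$GL_8$. Its cuspidal constituents are unitary, because $M$ is pure of weight
zero. So there is no zero, by \cite{js}.
\end{proof}

The proof also compares the two characteristics. Each summand of type $G_2$ in
the pure part of $H^{2i}(\X_3^n)$ contributes one algebraic class over
$\overline\Q$, and two over $\overline\F_p$ when $p$ is as in (C). All other
summands contribute equally.

\begin{cor}
Every absolute Hodge class on $X$ is algebraic. If $n\geq8$, then for a set of
primes $p$ of density one, $X_{\overline\F_p}$ has algebraic classes of
codimension $11$ which are not specializations of algebraic classes on
$X_{\overline\Q}$.
\end{cor}

\begin{proof}
An absolute Hodge class is a Tate class for every $\ell$, so the first statement
follows from (A). For the second, take $\lambda=(8,4,4)$ and
$\psi=\Delta[2]\oplus\Sym^2\Delta$, where $\Delta$ is the eigenform of weight
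$12$. Then $B=6$, and $M^{ss}$ is a twist of $\rho_\Delta\otimes\rho_\Delta$, so
$\psi$ is of type $G_2$. When $n\geq8$, the local system $V_\lambda$ occurs in
degree $16$ of the cohomology of the fibres of $\X_3^n$. Hence $M$ is a summand of
the pure part of $H^{22}(\X_3^n)$.
\end{proof}

\end{document}
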